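\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{a4wide}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Tt}{\mathcal T}
\newcommand{\Qq}{\mathcal Q}
\newcommand{\Xx}{\mathcal X}
\newcommand{\Dd}{\mathcal D}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Pp}{\mathcal P}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\Mgn}{\mathcal M_{g,n}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\WP}{WP}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
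\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Rigidity of totally geodesic subvarieties of $\Mgn$]{Local and global rigidity of totally geodesic subvarieties of the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every subvariety of $\Mgn$ that is totally geodesic for the Teichm\"uller metric is locally rigid, answering a question of Arana-Herrera and Wright. This was known for curves, by McMullen, and for regular or totally marked covering constructions, by Serv\'an. The local statement comes from a global one, valid for both the Teichm\"uller and the Weil--Petersson metric. Suppose that the monodromy of a non-isotrivial family of curves stabilizes a totally geodesic complex submanifold $M$ of Teichm\"uller space, and that the base has no nonconstant bounded plurisubharmonic function. Then the classifying map takes values in $M$.
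\end{abstract}

\maketitle

\section{Introduction}

Fix $g$ and $n$ with $3g-3+n>0$. Write $\Tt=\Tt_{g,n}$ for Teichm\"uller space, $\PMod$ for the pure mapping class group, and $\pi:\Tt\to\Mgn=\Tt/\PMod$ for the quotient map. Both the Teichm\"uller metric and the Weil--Petersson metric descend to $\Mgn$, and each singles out a class of subvarieties.

Let $M\subset\Tt$ be a closed connected complex submanifold of positive dimension, and let $\Gamma_M$ be its stabilizer in $\PMod$. We call $M$ \emph{Teichm\"uller}, respectively \emph{Weil--Petersson}, if it contains the geodesic of that metric through any two of its points. In either case we call $M$ \emph{geodesic}. Following Serv\'an \cite{Ser}, we also allow marked points to be forgotten: $M$ is \emph{almost geodesic} if a forgetful map $\Tt_{g,n}\to\Tt_{g,m}$, with $m\le n$ and $3g-3+m>0$, carries it biholomorphically onto a geodesic submanifold. An irreducible algebraic subvariety $N\subset\Mgn$ is given the same names as its \emph{lifts}, the irreducible components of $\pi^{-1}(N)$.

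To avoid orbifold points, fix a torsion-free subgroup $\Lambda<\PMod$ of finite index. If $M$ is a lift of an almost geodesic subvariety and $\Gamma$ has finite index in $\Gamma_M\cap\Lambda$, we call
\[ f:X=M/\Gamma\longrightarrow \Tt/\Lambda \]
an \emph{almost geodesic immersion}. The manifold $X$ is quasi-projective, $f$ is a proper immersion, and for $\Gamma=\Gamma_M\cap\Lambda$ it is the normalization of its image \cite[Section 3]{Ser}. A \emph{deformation} of $f$ is a holomorphic family
\[ f_t:X_t\to\Tt/\Lambda,\qquad t\in\Delta,\qquad (X_0,f_0)=(X,f), \]
whose total space is smoothly a product (Definition \ref{def:deformation}). A connected complex manifold is \emph{Liouville} if its bounded plurisubharmonic functions are constant. Quasi-projective manifolds are Liouville. Our main theorem is as follows.

\begin{theorem}[\textbf{Local rigidity}]\label{thm:local}
Let $f_t:X_t\to\Tt/\Lambda$ be a deformation of an almost geodesic immersion $f:X\to\Tt/\Lambda$, with every $X_t$ Liouville. Then $f_t=f\circ h_t$ for a holomorphic family of maps $h_t:X_t\to X$ with $h_0=\mathrm{id}$. The maps $h_t$ are biholomorphisms, so that the deformation is trivial, in each of the following cases:
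\begin{enumerate}
\item[(a)] every $f_t$ is a proper immersion;
\item[(b)] the family $(X_t)$ has a relative normal crossing compactification;
\item[(c)] $X$ is a curve and every $X_t$ has finite type.
\end{enumerate}
\end{theorem}

McMullen \cite{McM} proved that Teichm\"uller curves are rigid, and Arana-Herrera and Wright \cite[Question 10.6]{AHW} asked whether Teichm\"uller subvarieties of higher dimension are rigid too. Serv\'an \cite[Theorem 1.1]{Ser} proved case (a) for almost Weil--Petersson subvarieties and quasi-projective $X_t$, and deduced a positive answer for certain covering constructions. Theorem \ref{thm:local} contains these results and gives a positive answer for every Teichm\"uller subvariety. In case (b), as in McMullen's theorem, nothing is assumed about the maps $f_t$.

The theorem is a consequence of the next one, in which no deformation appears and $\pi(M)$ need not be algebraic.

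\begin{theorem}[\textbf{Global rigidity}]\label{thm:global}
Let $M\subset\Tt$ be almost geodesic, and let $X$ be a Liouville manifold or orbifold. Every nonconstant holomorphic map $\phi:\widetilde X\to\Tt$ that is equivariant for a homomorphism $\pi_1(X)\to\Gamma_M$ has image in $M$.
\end{theorem}

For almost Weil--Petersson $M$ and algebraic $X$ this is \cite[Theorem 3.7]{Ser}. Some hypothesis on $X$ is needed: a nonconstant bounded holomorphic function on $X$ gives nonconstant maps with trivial monodromy through every point of $\Tt$. Behind Theorem \ref{thm:global} is the following fact about the complex geometry of the pair $(\Tt,M)$.

\begin{theorem}[\textbf{Barriers}]\label{thm:barrier}
For every geodesic submanifold $M\subset\Tt$ there is a bounded, $\Gamma_M$-invariant, plurisubharmonic function $V:\Tt\to[0,\infty)$ that vanishes exactly on $M$ and is strictly plurisubharmonic on $\Tt\setminus M$.
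\end{theorem}

\begin{remark}
Suppose that $\dim X\ge2$ and that neither (a) nor (b) holds. Theorem \ref{thm:local} still says that the image cannot move: $f_t(X_t)\subset f(X)$. We do not know whether the homotopy equivalences $h_t$ must then be biholomorphisms, even when every $X_t$ is quasi-projective.
\end{remark}

\noindent\textbf{Examples: Covering constructions and primitive surfaces.}
Let $h:(\Sigma',v)\to(\Sigma,u)$ be an orientation-preserving branched cover of marked surfaces such that $h^{-1}(u)$ is the union of $v$ and the ramification points. Pulling back complex structures gives a holomorphic isometric embedding $\Tt(\Sigma,u)\to\Tt(\Sigma',v)$, called a \emph{covering construction}, whose image is the lift of a Teichm\"uller subvariety \cite{MMW,BS}. It is \emph{totally marked} if $v=h^{-1}(u)$, and \emph{regular} if $h$ is Galois. Three Teichm\"uller surfaces, in $\mathcal M_{1,3}$, $\mathcal M_{1,4}$ and $\mathcal M_{2,1}$, that are not covering constructions were found in \cite{MMW,EMMW}.

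Recently Jia \cite{Jia} showed that every Teichm\"uller submanifold of dimension at least three is the image of a covering construction, which need not be regular or totally marked. Hu and Zuo \cite{HZ} showed that Weil--Petersson curves are arithmetic Teichm\"uller curves. Our proofs use neither classification.

\medskip\noindent\textbf{Application 1. Rigidity of all covering constructions.}
Serv\'an's result \cite[Corollary 1.6]{Ser} treats the totally marked covering constructions and, with a low-complexity exception, the regular ones. The following is a special case of Theorems \ref{thm:local} and \ref{thm:global}.

\begin{corollary}\label{cor:covering}
Let $M$ be the image of any covering construction, or a lift of one of the three surfaces of \cite{MMW,EMMW}. Then the normalization map of $\pi(M)$ is locally rigid in the sense of Theorem \ref{thm:local}. Moreover, all fibers of a non-isotrivial family of curves over a quasi-projective manifold, with monodromy in $\Gamma_M$, lie in $\pi(M)$.
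\end{corollary}

For instance, the covers of $\mathbb P^1$ of degree five with six branch points, each of profile $(2,3)$, sweep out Teichm\"uller threefolds in $\mathcal M_5$. These covers are neither regular nor totally marked.

\medskip\noindent\textbf{Application 2. Characterization of geodesic submanifolds.}
The first item below involves no group at all. The second carries \cite[Corollary 1.11]{Ser} over to the Teichm\"uller metric.

\begin{corollary}[\textbf{Maximality}]\label{cor:maximal}\mbox{}
\begin{enumerate}
\item Let $M$ be a Teichm\"uller submanifold. A closed irreducible analytic subset of $\Tt$ of positive dimension that stays within bounded Teichm\"uller distance of $M$ is contained in $M$.
\item Let $M$ and $M'$ be lifts of almost geodesic subvarieties. If $\Gamma_M\cap\Gamma_{M'}$ has finite index in $\Gamma_M$, then $M\subset M'$. In particular $\Gamma_M$ determines $M$, and it is its own commensurator in $\PMod$.
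\end{enumerate}
\end{corollary}

\noindent\textbf{Paper overview.}
The argument of \cite{Ser} composes $\phi$ with the orthogonal projection to $M$ and compares energies, following \cite{AAS}. It depends on negative curvature, which the Teichm\"uller metric lacks. Nor can one project holomorphically, since Teichm\"uller discs need not be holomorphic retracts \cite{Mar}; see also \cite{AANZ}. We replace the projection by a minimum principle.

Section \ref{sec:prelim} collects background. Section \ref{sec:barriers} explains how barriers are used, and how one is obtained from a plurisubharmonic function that tends to $-\infty$ along $M$. In Section \ref{sec:ext} we prove that
\[ e(x,q)=\Ext_x(F(q))-\|q\| \]
is plurisubharmonic jointly in a point $x\in\Tt$ and a quadratic differential $q$, which may live on any other surface. Here $F(q)$ is the vertical foliation of $q$. Section \ref{sec:teich} contains the key step. If $M$ is Teichm\"uller, then $e$ is negative on certain middle-dimensional cycles in the bundle of quadratic differentials tangent to $M$. The Morse theory of Stein manifolds turns this into the minimum principle, and then into a barrier. The Weil--Petersson case of Theorem \ref{thm:barrier} is a curvature computation, given in Section \ref{sec:wp}. Section \ref{sec:rigidity} completes the proofs of the results stated above.

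\section{Teichm\"uller geometry and extremal length}\label{sec:prelim}

\subsection{Basic definitions}
General references are \cite{Gar,FLP}. We write $d$ for the Teichm\"uller distance, which is the Kobayashi distance of $\Tt$, and $\Mod$ for the full mapping class group. We fix a Bers embedding $\beta:\Tt\to\CC^{3g-3+n}$. Its image is a bounded Stein domain. We abbreviate plurisubharmonic to \emph{psh}.

Let $b:\Qq\to\Tt$ be the bundle of integrable holomorphic quadratic differentials, with fibers $Q(x)$ and norm $\|q\|=\int|q|$. A differential $q$ has a vertical foliation $F(q)\in\MF$, with measure $|\Re\sqrt q|$, and a horizontal foliation $G(q)=F(-q)$. Their intersection number is $i(F(q),G(q))=\|q\|$. The map $(b,F):\Qq\to\Tt\times\MF$ is a homeomorphism \cite{HM,Gar}. Writing $q_F(x)$ for its inverse, \emph{extremal length} is the continuous function $\Ext_x(F)=\|q_F(x)\|$. It is homogeneous of degree two in $F$, and Kerckhoff \cite{Ker} showed that
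\begin{equation}\label{eq:kerckhoff}
\Ext_x(F)\le e^{2d(x,y)}\Ext_y(F).
\end{equation}
Minsky's inequality $i(F,G)^2\le\Ext_x(F)\Ext_x(G)$ \cite{Min} gives
\begin{equation}\label{eq:dual}
\Ext_x(F)=\max_{G\in\MF}\bigl\{2\,i(F,G)-\Ext_x(G)\bigr\},
\end{equation}
with the maximum attained at $G=G(q_F(x))$. For a simple closed curve $\alpha$,
\begin{equation}\label{eq:dirichlet}
\Ext_x(\alpha)=\inf_u\int_A|\nabla u|^2,
\end{equation}
where $u$ runs over the smooth functions on embedded annuli $A\subset x$ with core $\alpha$ that equal $0$ on one boundary curve and $1$ on the other.

The Teichm\"uller flow $a_t$ on $\Qq$ is defined by $F(a_tq)=e^{-t}F(q)$ and $G(a_tq)=e^tG(q)$. For $q\ne0$ the path $t\mapsto b(a_tq)$ is a unit speed geodesic. The map $\exp_y(q)=b(a_{\|q\|}q)$ is a homeomorphism $Q(y)\to\Tt$, and geodesic segments depend continuously on their endpoints.

\medskip\noindent\textbf{The geodesic bundle.}
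Let $M$ be a Teichm\"uller submanifold of dimension $k$. Let $QM\subset\Qq|_M$ consist of the zero section and the differentials whose geodesics lie in $M$. It is invariant under $a_t$, and $\exp_y(Q_yM)=M$, so $M$ is contractible. Benirschke and Serv\'an \cite[Proposition 3.1]{BS} proved that \emph{$QM$ is a holomorphic subbundle of rank $k$}. (If $k=1$, then $M$ is a Teichm\"uller disc, and $QM$ is spanned by the holomorphic section $\tau\mapsto(\Re\sqrt q+\tau\Im\sqrt q)^2$.) Thus $QM$ is a contractible Stein manifold of dimension $2k$.

\subsection{Period coordinates}
Suppose that $n=0$. The differentials with simple zeros form the complement $\Qq^\circ$ of a proper analytic subset of $\Qq$. For $q\in\Qq^\circ$, let $\widehat\Sigma$ be the double cover on which $\sqrt q$ is defined, and let $H$ be the anti-invariant part of $H^1(\widehat\Sigma;\CC)$. The class $[\sqrt q]\in H$ is a local holomorphic coordinate on $\Qq^\circ$ \cite{HM}. Put
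\[ \omega(\xi,\eta)=\frac12\int_{\widehat\Sigma}\xi\wedge\eta,\qquad \mathsf h(\xi,\eta)=\frac i2\,\omega(\xi,\bar\eta). \]
If $\xi=[\sqrt q]$, then $\|q\|=\omega(\Re\xi,\Im\xi)=\mathsf h(\xi,\xi)$. In the Hodge decomposition of $H$ at $q$, the Hermitian form $\mathsf h$ is positive on $H^{1,0}$ and negative on $H^{0,1}$. The derivative of the period coordinate along the fiber of $b$ is $\psi\mapsto[\psi/2\sqrt q]$, an isomorphism $Q(b(q))\to H^{1,0}$.

Nearby differentials are obtained by deforming affinely the triangles of a triangulation by saddle connections. Hence, in a small product chart, $F(q)$ depends only on $\Re[\sqrt q]$ and $G(q)$ depends only on $\Im[\sqrt q]$.

\section{$\Gamma$-deformations and barriers}\label{sec:barriers}

\begin{definition}[\textbf{Liouville orbifolds and $\Gamma$-deformations}]
An \emph{orbifold} $X$ is a connected complex manifold $\widetilde X$ together with a properly discontinuous holomorphic action of a group $\pi_1(X)$. It is \emph{Liouville} if every bounded invariant psh function on $\widetilde X$ is constant. For $\Gamma<\Mod$, a \emph{$\Gamma$-deformation} over $X$ is a holomorphic map $\widetilde X\to\Tt$ that is equivariant for a homomorphism $\pi_1(X)\to\Gamma$.
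\end{definition}

The second notion is from \cite[Definition 3.6]{Ser}. Bounded psh functions extend across proper analytic subsets, so the complement of such a subset in a compact connected manifold is Liouville. So is every parabolic Riemann surface. The algebraic orbifolds of \cite{Ser} may be singular. Their regular loci are dense and Liouville, so our results apply to them as well.

In the rest of this section $Y$ is either $\Tt$ or $\Tt\times\Tt$, with the diagonal action of $\Mod$, and $\beta_1$ is $\beta$ applied to the first coordinate.

\begin{definition}[\textbf{Barrier}]
Let $\Gamma<\Mod$ and let $Z\subset Y$ be closed and $\Gamma$-invariant. A \emph{barrier} for $(Z,\Gamma)$ is a bounded $\Gamma$-invariant psh function $V:Y\to[0,\infty)$ such that $V^{-1}(0)=Z$, and such that near each point of $Y\setminus Z$ the function $V-c|\beta_1|^2$ is psh for some $c>0$.
\end{definition}

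Theorem \ref{thm:barrier} says that $(M,\Gamma_M)$ has a barrier when $M$ is geodesic.

\begin{lemma}\label{lem:use}
Suppose that $(Z,\Gamma)$ has a barrier and that $X$ is Liouville. Let $\Phi:\widetilde X\to Y$ be holomorphic and equivariant for a homomorphism $\pi_1(X)\to\Gamma$. If the first coordinate of $\Phi$ is not constant, then $\Phi(\widetilde X)\subset Z$.
\end{lemma}

\begin{proof}
The function $V\circ\Phi$ is constant. If the constant were positive, then $-|\beta_1\circ\Phi|^2$ would be psh, and so $\beta_1\circ\Phi$ would be constant.
\end{proof}

\begin{lemma}\label{lem:symmetrize}
Let $Z\subset Y$ be closed and $\Gamma$-invariant. Let $u$ be a psh function on $Y$ that is bounded above, equal to $-\infty$ on $Z$, and locally bounded on $Y\setminus Z$. Suppose that $u\circ\gamma\to-\infty$ uniformly on compact sets as $\gamma$ leaves every finite subset of $\Gamma$. Then $(Z,\Gamma)$ has a barrier.
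\end{lemma}

\begin{proof}
Let $v=\exp(u+|\beta_1|^2)$ and $V=\sup_{\gamma\in\Gamma}v\circ\gamma$. This function is bounded and invariant, and it vanishes exactly on $Z$. Since $v\circ\gamma\to0$ uniformly on compact sets, $V$ is a locally uniform limit of finite maxima of psh functions, so it is psh. Near a point outside $Z$, the function $v$ has a positive lower bound, so $V$ is the maximum of finitely many $v\circ\gamma$. Each of these has a positive lower bound there and satisfies
$dd^c(v\circ\gamma)\ge(v\circ\gamma)\,dd^c|\beta_1\circ\gamma|^2$. As $\beta\circ\gamma$ is an embedding, the right side is locally at least $c\,dd^c|\beta_1|^2$.
\end{proof}

The decay needed in Lemma \ref{lem:symmetrize} will come from the Bers boundary. The next lemma repackages the argument of Imayoshi and Shiga \cite{IS}.

\begin{lemma}\label{lem:bers}
There is a negative pluriharmonic function $w$ on $\Tt$ with the following property. If $x_j$ leaves every compact subset of $\Tt$ and $d(x_j,y_j)$ is bounded, then
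\[ w(x_j)+\log|\beta(x_j)-\beta(y_j)|\longrightarrow-\infty. \]
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the Fuchsian group used to define $\beta$. A point $\psi$ of the closure of $\beta(\Tt)$ is the Schwarzian derivative of a univalent function $W_\psi$ on the lower half-plane $\mathbb L$, which we normalize by its $2$-jet at a point. Let $\chi_\psi:\Gamma_0\to\mathrm{PSL}_2(\CC)$ be its holonomy. List the hyperbolic elements of $\Gamma_0$ as $\gamma_1,\gamma_2,\dots$. The function $T_l(\psi)=\tr^2\chi_\psi(\gamma_l)-4$ extends to an entire function and has no zero in $\beta(\Tt)$. Choose $A_l>\sup_{\beta(\Tt)}|T_l|$, and then $\varepsilon_l>0$ so small that
\[ w=\sum_l\varepsilon_l\log\bigl(|T_l\circ\beta|/A_l\bigr) \]
converges uniformly on compact subsets of $\Tt$.

Both terms in the statement are bounded above. After passing to a subsequence, we may assume that $\beta(x_j)\to\psi\in\partial\beta(\Tt)$ and $\beta(y_j)\to\psi'$. If some $T_l(\psi)=0$, then $w(x_j)\to-\infty$. Otherwise $\chi_\psi(\Gamma_0)$ is a boundary group without accidental parabolics. Such a group is totally degenerate \cite{Bers,Mas}, meaning that $W_\psi(\mathbb L)$ is its whole domain of discontinuity.

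The maps $W_{\beta(y_j)}\circ W_{\beta(x_j)}^{-1}$ extend to uniformly quasiconformal homeomorphisms of the sphere conjugating $\chi_{\beta(x_j)}$ to $\chi_{\beta(y_j)}$. They converge on $W_\psi(\mathbb L)$ to $W_{\psi'}\circ W_\psi^{-1}$. A subsequence therefore converges to a quasiconformal conjugacy from $\chi_\psi$ to $\chi_{\psi'}$ that is conformal off the limit set. By Sullivan's theorem \cite{Sul}, the limit set of a finitely generated Kleinian group carries no invariant line field, so this conjugacy is a M\"obius map. Hence $\psi=\psi'$, and the second term tends to $-\infty$.
\end{proof}

We obtain the following form of the Imayoshi--Shiga theorem.

\begin{proposition}\label{prop:IS}
Let $\phi,\phi':\widetilde X\to\Tt$ be $\Mod$-deformations over a Liouville orbifold, equivariant for the same homomorphism. If $\phi$ is not constant, then $\phi=\phi'$.
\end{proposition}

\begin{proof}
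The action of $\Mod$ on $\Tt$ is isometric and properly discontinuous. So, by Lemma \ref{lem:bers}, the function $u(x,y)=w(x)+\log|\beta(x)-\beta(y)|$ satisfies the hypotheses of Lemma \ref{lem:symmetrize} for the diagonal in $\Tt\times\Tt$. Apply Lemma \ref{lem:use} to $(\phi,\phi')$.
\end{proof}

\section{Joint plurisubharmonicity of extremal length}\label{sec:ext}

Liu and Su \cite{LS} proved that $\Ext_x(F)$ is psh in $x$ for fixed $F$, and Miyachi \cite{Miy} used period coordinates to compute its Levi form. We need to vary the foliation as well.

\begin{theorem}\label{thm:psh}
The continuous function $e(x,q)=\Ext_x(F(q))-\|q\|$ is psh on $\Tt\times\Qq$.
\end{theorem}

We first remove the marked points. If $n>0$, choose a finite branched cover by a closed surface of genus at least two, such that every preimage of a marked point is ramified and there is no other ramification. Pullback gives holomorphic maps on $\Tt$ and on $\Qq$. It takes $q_F(x)$ to the differential associated with the pullbacks of $F$ and $x$, so it multiplies $e$ by the degree. \emph{We may therefore assume in this section that $n=0$.}

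The function $e$ is not smooth. We will show that it is semiconvex on $\Tt\times\Qq^\circ$, which allows us to test its Levi form at generic points only. The first lemma is a flat version of the familiar convexity of intersection numbers in train track coordinates.

\begin{lemma}\label{lem:convex}
For every simple closed curve $\alpha$, the function $q\mapsto i(F(q),\alpha)$ is convex on every convex period chart of $\Qq^\circ$.
\end{lemma}

\begin{proof}
The function is continuous. So it suffices to find, near each $q_0$, a real linear function $\ell$ of the periods such that $i(F(q),\alpha)\ge\ell(q)$, with equality at $q_0$. We use two standard facts \cite[Expos\'e 5]{FLP}.
\begin{enumerate}
\item[(i)] A closed $q$-geodesic minimizes $\int|\Re\sqrt q|$ in its free homotopy class.
\item[(ii)] Consider a chain of non-vertical saddle connections such that, at every junction, each of the two angles contains a vertical prong. Then the chain minimizes $\int|\Re\sqrt q|$ in its homotopy class, which is free if the chain is closed and relative to the endpoints otherwise.
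\end{enumerate}

Represent $\alpha$ by a closed $q_0$-geodesic that is a chain of saddle connections $\sigma_1,\dots,\sigma_r$. These persist for $q$ near $q_0$. Put
\[ \ell(q)=\sum_{\sigma_j\text{ not vertical for }q_0}\ \int_{\sigma_j}|\Re\sqrt q|. \]
This is linear in the periods near $q_0$, and $\ell(q_0)=i(F(q_0),\alpha)$ by (i). At $q_0$ all angles at the junctions are at least $\pi$. Hence the condition in (ii) holds at every junction of two non-vertical $\sigma_j$, and it continues to hold for $q$ near $q_0$. If no $\sigma_j$ is vertical, then (ii) gives $i(F(q),\alpha)=\ell(q)$. If all are vertical, then $\ell=0$.

In the remaining case, cut the chain into maximal arcs consisting only of vertical, or only of non-vertical, saddle connections. At a cut point the two angles are not multiples of $\pi$, so both exceed $\pi$. For $q$ near $q_0$, replace each arc by the $q$-geodesic homotopic to it relative to its endpoints. Geodesics in the universal cover are unique, so the new arcs, and their directions at the endpoints, converge to the old ones as $q\to q_0$. Thus the angles at the cut points still exceed $\pi$, and the new arcs form a closed $q$-geodesic. By (i) its transverse measure is $i(F(q),\alpha)$. By (ii) the replacements of the non-vertical arcs contribute at least $\ell(q)$.
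\end{proof}

\begin{lemma}\label{lem:semiconvex}
Every point of $\Tt\times\Qq^\circ$ has a holomorphic chart in which $e$ is the sum of a convex function and a smooth function.
\end{lemma}

\begin{proof}
Near $x_0\in\Tt$ use a chart $\tau\mapsto x_\tau$ given by smooth Beltrami differentials $\mu_\tau$ on $x_0$, linear in $\tau$, with $\tau$ in a small ball on which $\|\mu_\tau\|_\infty\le1/2$. Let $q$ range over a relatively compact convex period chart. The Dirichlet integral of a real function $u$ for the conformal structure $x_\tau$ is
\[ D_\tau(u)=4\int\frac{|u_{\bar z}-\mu_\tau u_z|^2}{1-|\mu_\tau|^2}. \]
Thus there is a constant $C$, independent of $u$, such that $D_0(u)\le CD_\tau(u)$ and the Hessian of $\tau\mapsto D_\tau(u)$ has norm at most $CD_0(u)$.

Weighted simple closed curves are dense in $\MF$. So \eqref{eq:dual} and \eqref{eq:dirichlet} give
\[ \Ext_{x_\tau}(F(q))=\sup\bigl\{2c\,i(F(q),\alpha)-c^2D_\tau(u)\bigr\}, \]
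the supremum being over $c>0$, curves $\alpha$, and functions $u$ as in \eqref{eq:dirichlet}. The maximizer in \eqref{eq:dual} has the same extremal length as $F$. Hence the supremum is approached by triples $(c,\alpha,u)$ for which $c^2D_\tau(u)$ is close to $\Ext_{x_\tau}(F(q))$, a quantity bounded on our chart. We may thus restrict to the triples with $c^2D_0(u)\le K$, for some $K$ independent of $(\tau,q)$. By Lemma \ref{lem:convex}, each function in the restricted supremum becomes convex after adding $CK|\tau|^2$. So the supremum does too. Finally, $\|q\|$ is a quadratic form in the periods.
\end{proof}

\begin{lemma}\label{lem:bilinear}
Let $q_0\in\Qq^\circ$ have no vertical saddle connection, let $x_0\in\Tt$, and let $p_0=q_{F(q_0)}(x_0)$. Then $p_0\in\Qq^\circ$. Moreover, the spaces $H$ at $q_0$ and at $p_0$ can be identified, preserving $\omega$ and the real structure, so that for all $q$ near $q_0$ and $p$ near $p_0$,
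\[ i(F(q),G(p))=\omega\bigl(\Re[\sqrt q],\Im[\sqrt p]\bigr). \]
\end{lemma}

\begin{proof}
Let $W=\{p\in\Qq:F(p)=F(q_0)\}$, which is homeomorphic to $\Tt$. The vertical foliation of $q_0$ has only three-pronged singularities and no saddle connection, so it admits no Whitehead move. Hence the vertical foliation of each $p\in W$ is isotopic to it, and $W\subset\Qq^\circ$. Near a point of $W$, the locus where the real part of the period is constant lies in $W$ and has the same dimension. By invariance of domain it is open in $W$.

Join $q_0$ to $p_0$ by a path in $W$, and continue the period coordinate along it. The real part of the period stays equal to $\Re[\sqrt{q_0}]$. In each chart along the path, $F$ is a function of the real part, and consecutive charts give the same germ of this function at $\Re[\sqrt{q_0}]$. Consequently, for $q$ near $q_0$ and $p$ near $p_0$, the differential $p'$ near $p_0$ with period $\Re[\sqrt q]+i\Im[\sqrt p]$ satisfies $F(p')=F(q)$ and $G(p')=G(p)$. Both sides of the stated formula equal $\|p'\|$.
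\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:psh}]
Let $(x_0,q_0)$ and $p_0$ be as in Lemma \ref{lem:bilinear}, and let $s\mapsto(x_s,q_s)$ be a holomorphic disc through $(x_0,q_0)$. Extend $p_0$ to a holomorphic family $p_s\in Q(x_s)$, and put $\xi_s=[\sqrt{q_s}]$ and $\eta_s=[\sqrt{p_s}]$. Take $G=G(p_s)$ in \eqref{eq:dual}. Since $\Ext_{x_s}(G(p_s))=\|p_s\|$, we find for small $s$ that
\[ e(x_s,q_s)\ge L(s):=2\,\omega(\Re\xi_s,\Im\eta_s)-\mathsf h(\eta_s,\eta_s)-\mathsf h(\xi_s,\xi_s), \]
with equality at $s=0$. The identity $2\omega(\Re\xi,\Im\eta)=\Im\omega(\xi,\eta)+\mathsf h(\xi,\eta)+\mathsf h(\eta,\xi)$ gives
\[ L(s)=\Im\omega(\xi_s,\eta_s)-\mathsf h(\xi_s-\eta_s,\xi_s-\eta_s). \]
The first term is harmonic, so
\[ \partial_s\partial_{\bar s}L(0)=-\mathsf h(\xi_0'-\eta_0',\xi_0'-\eta_0'). \]
Replacing $p_s$ by $p_s+s\psi_s$, with $\psi_s\in Q(x_s)$ holomorphic, adds $[\psi_0/2\sqrt{p_0}]$ to $\eta_0'$. This is an arbitrary element of the space $H^{1,0}$ at $p_0$. We may therefore choose $p_s$ so that $\xi'_0-\eta'_0\in H^{0,1}$, and then $\partial_s\partial_{\bar s}L(0)\ge0$.

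By Lemma \ref{lem:semiconvex} and Alexandrov's theorem, $e$ has a second-order Taylor expansion at almost every point of $\Tt\times\Qq^\circ$, and its distributional Hessian is the pointwise Hessian plus a nonnegative singular measure. The differentials with a vertical saddle connection lie in countably many real hyperplanes, so they form a null set. By the previous paragraph, the pointwise Levi form of $e$ is nonnegative almost everywhere. Hence $e$ is psh on $\Tt\times\Qq^\circ$. The complement of this set is a proper analytic subset and $e$ is continuous, so $e$ is psh everywhere.
\end{proof}

\section{The case of a Teichm\"uller submanifold}\label{sec:teich}

Throughout this section $M\subsetneq\Tt$ is a Teichm\"uller submanifold of dimension $k$. (For $M=\Tt$ the zero function is a barrier.) Our goal is the following.

\begin{proposition}\label{prop:u}
There is a psh function $u$ on $\Tt$ that is bounded above, equal to $-\infty$ on $M$, and locally bounded on $\Tt\setminus M$, such that $u(x_j)\to-\infty$ whenever $x_j$ leaves every compact set and $d(x_j,M)$ stays bounded.
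\end{proposition}

We begin with a coarse projection to $M$.

\begin{lemma}\label{lem:projection}
There are a continuous map $P:\Tt\to M$ and a constant $C$ such that $d(x,P(x))\le C(d(x,M)+1)$ for all $x$.
\end{lemma}

\begin{proof}
Triangulate $\Tt$ by simplices of diameter at most $1$, and send each vertex to a nearest point of $M$. Extend over the skeleta in turn: send the barycenter of a simplex to the image of one of its vertices, and send the segments from the barycenter to the boundary to geodesics. These geodesics lie in $M$. If $x$ lies in a simplex, the images of its vertices are within $d(x,M)+2$ of $x$. A geodesic with endpoints within $R$ of $x$ stays within $2R$ of $x$, and there are at most $2\dim_\CC\Tt$ steps.
\end{proof}

For $x\in\Tt$ define
\[ t(x)=d(x,P(x))+1,\qquad B(x)=\{y\in M: d(y,P(x))\le t(x)\}. \]
The set $B(x)$ is compact, and it lies within $2t(x)$ of $x$. If there were a holomorphic retraction $r:\Tt\to M$ with $r(x)\in B(x)$, the next lemma would be the maximum principle for $z\mapsto\theta(z,r(\phi(z)))$.

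\begin{lemma}[\textbf{Minimum principle}]\label{lem:minimum}
Let $\Delta'$ be an open disc containing $\overline\Delta$, let $\phi:\Delta'\to\Tt$ be holomorphic, and let $\theta$ be a continuous psh function on $\Delta'\times M$. Suppose that $\theta(z,y)<0$ whenever $|z|=1$ and $y\in B(\phi(z))$. Then $\theta(0,y)<0$ for some $y\in M$.
\end{lemma}

\begin{proof}
Suppose that $\theta(0,\cdot)\ge0$. The manifold $S=\Delta'\times QM$ is Stein and contractible, of complex dimension $\nu=2k+1$. By Theorem \ref{thm:psh}, the function
\[ \Theta(z,q)=e(\phi(z),q)+\theta(z,b(q)) \]
is continuous and psh on $S$. Let $U=\{\Theta<0\}$, and let $O\subset S$ be the product of $\{0\}$ with the zero section. Since $e(x,q)=0$ when $q=0$, the set $U$ is disjoint from $O$. We compute $H_\nu(U;\ZZ)$ in two ways.

\medskip\noindent\emph{Step 1: A sphere in $U$.}
Write $y_z=P(\phi(z))$ and $t_z=t(\phi(z))$. For $R>1$, the set
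\[ E=\{(z,v):|z|\le1,\ v\in Q_{y_z}M,\ \|v\|\le R\} \]
is a closed ball of real dimension $\nu+1$. Let $0_y$ denote the zero differential at $y$. For $s\in[0,1]$ define $c_s:E\to S$ by
\[ c_s(z,v)=\begin{cases}
\bigl(z,\ 0_{\exp_{y_z}(st_zv)}\bigr)&\text{if }\|v\|\le1,\\[2pt]
\bigl(z,\ (1-\|v\|^{-1})\,a_{st_z}v\bigr)&\text{if }\|v\|\ge1.
\end{cases} \]
The two formulas agree when $\|v\|=1$. They take values in $S$ because $M$ is a Teichm\"uller submanifold.

Write $c_1(z,v)=(z,q)$. Then $b(q)\in B(\phi(z))$. If $\|v\|\le1$, then $e(\phi(z),q)=0$. If $\|v\|\ge1$, then $\|q\|=\|v\|-1$ and $\Ext_{y_z}(F(v))=\|v\|$, so \eqref{eq:kerckhoff} gives
\[ e(\phi(z),q)=(\|v\|-1)\left(e^{-2t_z}\frac{\Ext_{\phi(z)}(F(v))}{\|v\|}-1\right)\le-(\|v\|-1)(1-e^{-2}). \]
In both cases $e(\phi(z),q)\le0$, so $\Theta\circ c_1<0$ where $|z|=1$. The function $\theta$ is bounded on the compact set of pairs $(z,y)$ with $|z|\le1$ and $y\in B(\phi(z))$. So, for $R$ large, $\Theta\circ c_1<0$ where $\|v\|=R$ as well. Thus $c_1(\partial E)\subset U$.

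\medskip\noindent\emph{Step 2: The sphere links $O$.}
Since $M$ is contractible, there is a continuous map $\tau:QM\to\CC^k$ that is a linear isomorphism on each fiber. Then $(z,q)\mapsto(z,\tau(q))$ maps $S\setminus O$ to $\CC^{k+1}\setminus\{0\}$. Each $c_s(\partial E)$ avoids $O$. The composite of $c_0|_{\partial E}$ with this map is
\[ (z,v)\longmapsto\bigl(z,\ \max(0,1-\|v\|^{-1})\,\tau(v)\bigr). \]
It is linearly homotopic in $\CC^{k+1}\setminus\{0\}$ to $(z,v)\mapsto(z,\tau(v))$, which has degree $\pm1$. Hence $c_1|_{\partial E}$ is nonzero in $H_\nu(S\setminus O;\ZZ)$, and so in $H_\nu(U;\ZZ)$.

\medskip\noindent\emph{Step 3: $H_\nu(U;\ZZ)=0$.}
This is a case of the theorem of Andreotti and Narasimhan on Runge pairs \cite{AN}; we recall the argument. Let $K\subset U$ be the support of a $\nu$-cycle, and let $m=\max_K\Theta<0$. Let $\rho\ge0$ be a smooth strictly psh exhaustion of $S$. For small $\varepsilon>0$, the function $\max(\Theta,m)+\varepsilon\rho$ is a continuous strictly psh exhaustion that is negative on $K$. Richberg's smoothing theorem \cite{Ric} and a small perturbation give a strictly psh Morse exhaustion $\psi\ge\Theta$ that is negative on $K$. Pick a regular value $c$ with $\max_K\psi<c<0$, so that $K\subset\{\psi\le c\}\subset U$.

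The critical points of $\psi$ have index at most $\nu$. Thus $S$ is obtained from $\{\psi\le c\}$, up to homotopy, by attaching cells of dimension at most $\nu$. So $H_\nu(\{\psi\le c\};\ZZ)$ injects into $H_\nu(S;\ZZ)=0$, and the cycle bounds in $U$. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:u}]
The function
\[ \lambda(x)=\max_{y\in B(x)}\log|\beta(x)-\beta(y)| \]
is upper semicontinuous and bounded above. Define
\[ u_0(x)=\inf_\phi\frac1{2\pi}\int_0^{2\pi}\lambda\bigl(\phi(e^{is})\bigr)\,ds, \]
where $\phi$ runs over the maps to $\Tt$ that are holomorphic near $\overline\Delta$ and satisfy $\phi(0)=x$. Poletsky's theorem \cite{Pol} states that this envelope of an upper semicontinuous function on a domain in $\CC^N$ is psh or identically $-\infty$. Constant discs show that $u_0\le\lambda$. We claim that
\begin{equation}\label{eq:lower}
u_0(x)\ge\log\dist\bigl(\beta(x),\beta(M)\bigr),
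\end{equation}
where $\dist$ is Euclidean distance.

Let $\phi$ be a disc as above, and let $A$ be a real number greater than the mean of $\lambda\circ\phi$ over the unit circle. By semicontinuity there is a harmonic polynomial $h$ with $h>\lambda\circ\phi$ on the circle and $h(0)<A$. Lemma \ref{lem:minimum} applies to
\[ \theta(z,y)=\max\bigl(\log|\beta(\phi(z))-\beta(y)|-h(z),\,-1\bigr). \]
It gives $y\in M$ with $\log|\beta(x)-\beta(y)|<h(0)<A$. This proves \eqref{eq:lower}.

Now put $u=u_0+w$, with $w$ as in Lemma \ref{lem:bers}. This function is bounded above. Since $M$ is closed in $\Tt$, \eqref{eq:lower} shows that it is locally bounded on $\Tt\setminus M$. Suppose that $x_j$ leaves every compact set and $d(x_j,M)$ is bounded, and let $y_j\in B(x_j)$ realize $\lambda(x_j)$. Then $d(x_j,y_j)$ is bounded by Lemma \ref{lem:projection}. So
\[ u(x_j)\le w(x_j)+\log|\beta(x_j)-\beta(y_j)|\longrightarrow-\infty. \]
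In particular $u|_M$ tends to $-\infty$ at infinity. As $M$ is connected and not compact, the maximum principle gives $u|_M\equiv-\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier} for the Teichm\"uller metric]
Let $K\subset\Tt$ be compact. As $\gamma$ leaves every finite subset of $\Gamma_M$, the sets $\gamma K$ leave every compact set and stay in a bounded neighborhood of $M$. So the function $u$ of Proposition \ref{prop:u} satisfies the hypotheses of Lemma \ref{lem:symmetrize}.
\end{proof}

\section{The case of a Weil--Petersson submanifold}\label{sec:wp}

In this section all metric notions refer to the Weil--Petersson metric, and $J$ is the complex structure. The metric is K\"ahler and has negative sectional curvature \cite{Wol86}. Its completion $\overline\Tt$ is $\mathrm{CAT}(0)$, and a geodesic segment in $\overline\Tt$ with one endpoint in $\Tt$ lies in $\Tt$, except possibly for its other endpoint \cite{DW,Wol03}. The curvature is not bounded away from zero, but the following bound is enough.

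\begin{lemma}\label{lem:curvature}
There is $\varepsilon>0$ such that $\langle R(\xi,\eta)\eta,\xi\rangle\le-16\varepsilon^2\langle\xi,J\eta\rangle^2$ for all tangent vectors $\xi,\eta$ at any point of $\Tt$.
\end{lemma}

\begin{proof}
Represent $\xi$ and $\eta$ by harmonic Beltrami differentials $\mu$ and $\nu$, and put $f=\mu\bar\nu$. Let $D=-2(\Delta-2)^{-1}$, where $\Delta$ is the hyperbolic Laplacian. The operator $D$ is positive and self-adjoint, has a positive kernel, and fixes the constants. Wolpert's curvature formula (\cite{Wol86}, and \cite{TZ} for $n>0$) expresses $-\langle R(\xi,\eta)\eta,\xi\rangle$ as a fixed positive multiple of
\[ \left(\int D(|\mu|^2)\,|\nu|^2-\int D(f)\,\bar f\right)+4\int D(\Im f)\,\Im f, \]
the integrals being taken with respect to hyperbolic area. The bracket is nonnegative, by the Cauchy--Schwarz inequality and the positivity of the kernel. The last integral is at least $(\int\Im f)^2/(2\pi(2g-2+n))$. Finally, $\int\Im f$ is a fixed nonzero multiple of $\langle\xi,J\eta\rangle$.
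\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:barrier} for the Weil--Petersson metric]
The closure $\overline M\subset\overline\Tt$ is convex, so the distance $\delta$ to $\overline M$ is a convex function. We show that $V=\tanh(\varepsilon\delta)$ is a barrier. It is continuous, bounded, invariant and nonnegative, and its zero set in $\Tt$ is $M$. The sub-mean value inequality is automatic at points of $M$, so it remains to prove strict plurisubharmonicity off $M$.

Let $x_0\in\Tt\setminus M$ and $\delta_0=\delta(x_0)$. The set $K=\{\delta\le\delta_0/2\}$ is convex, and $\delta=\delta_0/2+d_{\WP}(\cdot,K)$ outside it. The shortest path $\sigma:[0,\delta_0/2]\to\overline\Tt$ from $K$ to $x_0$ is the second half of the shortest path from $\overline M$ to $x_0$, so it lies in $\Tt$. Let $\Sigma$ be the image under $\exp_{\sigma(0)}$ of a small ball in $\sigma'(0)^\perp$. The second fundamental form of $\Sigma$ vanishes at $\sigma(0)$, so $\Sigma$ has no focal point along $\sigma$. Its normal exponential map therefore defines a smooth signed distance function $r$ on a neighborhood of $\sigma$, with $r(\sigma(t))=t$.

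Since $K$ is convex and $\sigma(0)$ is its nearest point to $x_0$, we have $r\le0$ on $K$ near $\sigma(0)$. For $x$ near $x_0$, the shortest path from $K$ to $x$ is close to $\sigma$. As $|\nabla r|=1$, it follows that
\[ \delta(x)\ge\delta_0/2+r(x)\quad\text{near }x_0,\qquad\text{with equality at }x_0. \]

Let $\xi\in T_{x_0}\Tt$, and let $\xi^\perp$ be its component orthogonal to $\sigma'=\nabla r$. Then
\[ \Hess r(\xi,\xi)=\int_\sigma\bigl(|Y'|^2-\langle R(Y,\sigma')\sigma',Y\rangle\bigr), \]
where $Y$ is the normal Jacobi field with $Y'(0)=0$ and final value $\xi^\perp$. We use twice the elementary inequality $\int_0^l(f'^2+\kappa^2f^2)\ge\kappa\tanh(\kappa l)f(l)^2$. First take $f=\langle Y,J\sigma'\rangle$. As $J\sigma'$ is parallel, Lemma \ref{lem:curvature} gives
\[ \Hess r(\xi,\xi)\ge4\varepsilon\tanh(2\varepsilon\delta_0)\langle\xi,J\sigma'\rangle^2. \]
Next take $f=|Y|$ on a short final segment of $\sigma$, where the curvature is bounded away from zero. This gives $\Hess r(\xi,\xi)\ge2c|\xi^\perp|^2$, with $c>0$ locally uniform in $x_0$. Average the two bounds, and add the results for $\xi$ and $J\xi$. Since $|\xi^\perp|^2+|(J\xi)^\perp|^2\ge|\xi|^2$, we get
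\[ \Hess r(\xi,\xi)+\Hess r(J\xi,J\xi)\ge2\varepsilon\tanh(2\varepsilon\delta_0)\bigl(dr(\xi)^2+dr(J\xi)^2\bigr)+c|\xi|^2. \]

The function $\chi(t)=\tanh(\varepsilon t)$ satisfies $\chi''=-2\varepsilon\tanh(\varepsilon t)\chi'$. So $v=\chi(\delta_0/2+r)$ satisfies
\[ \Hess v(\xi,\xi)+\Hess v(J\xi,J\xi)\ge c\,\chi'(\delta_0)|\xi|^2 \]
at $x_0$. The metric is K\"ahler, so the left side is a fixed positive multiple of the Levi form of $v$. Thus, at every point outside $M$, the function $V$ is touched from below by a smooth function whose Levi form has a locally uniform positive lower bound. By the maximum principle, $V$ is strictly psh there.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\begin{proof}[Proof of Theorem \ref{thm:global}]
If $M$ is geodesic, apply Lemma \ref{lem:use} to the barrier of Theorem \ref{thm:barrier}. The general case reduces to this one as in \cite[Proposition 4.11]{Ser}. Let $\Pp:\Tt\to\Tt_{g,m}$ be a forgetful map that carries $M$ biholomorphically onto a geodesic submanifold $M'$. Let $\Pp_*$ be the induced homomorphism of pure mapping class groups, and let $\Gamma<\Gamma_M$ be the monodromy group of $\phi$. Then $\Pp\circ\phi$ is a $\Gamma_{M'}$-deformation.

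Suppose that $\Pp\circ\phi$ is constant. Then $\Pp_*(\Gamma)$ fixes a point, so it is finite. The kernel of $\Pp_*|_{\Gamma_M}$ fixes $M$ pointwise, so it is finite too. Hence $\Gamma$ is finite. The bounded invariant psh function $\sum_{\gamma\in\Gamma}|\beta\circ\gamma\circ\phi|^2$ is then constant, which forces $\phi$ to be constant. This is a contradiction.

By the geodesic case, $\Pp\circ\phi$ has image in $M'$. The map $(\Pp|_M)^{-1}\circ\Pp\circ\phi$ is holomorphic, has image in $M$, and is equivariant for the same homomorphism as $\phi$. It equals $\phi$ by Proposition \ref{prop:IS}.
\end{proof}

\begin{definition}\label{def:deformation}
A \emph{deformation} of $f:X\to\Tt/\Lambda$ consists of a holomorphic submersion $\varpi:\Xx\to\Delta$ that is smoothly isomorphic to $X\times\Delta$ over $\Delta$, a holomorphic map $\Ff:\Xx\to\Tt/\Lambda$, and an identification of $(X_0,f_0)$ with $(X,f)$. Here $X_t=\varpi^{-1}(t)$ and $f_t=\Ff|_{X_t}$. A \emph{relative normal crossing compactification} is an extension of $\varpi$ to a proper holomorphic submersion $\overline\Xx\to\Delta$ such that $\Dd=\overline\Xx\setminus\Xx$ is locally of the form $z_1\cdots z_l=0$, in coordinates $(z_1,\dots,z_k,t)$.
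\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Write $X=M/\Gamma$. The manifold $M$ is contractible, so $\pi_1(\Xx)=\pi_1(X)=\Gamma$. Lift $\Ff$ to a $\Gamma$-equivariant map $\widetilde\Xx\to\Tt$ that restricts to the inclusion of $M$ on the central fiber. The fiber of $\widetilde\Xx$ over $t$ is the universal cover of $X_t$. The group $\Gamma$ is nontrivial, because $X$ is Liouville and $M$ is not, and it acts freely on $\Tt$. So the lift is nonconstant on every fiber. By Theorem \ref{thm:global} it takes values in $M$. It descends to a holomorphic map
\[ \Hh:\Xx\to X\qquad\text{with}\qquad \Ff=f\circ\Hh,\quad \Hh|_{X_0}=\mathrm{id}. \]
Put $h_t=\Hh|_{X_t}$. Since $\Xx$ is smoothly a product, $\Hh$ and all the $h_t$ are homotopy equivalences. This proves the first assertion.

\medskip\noindent\emph{Case (a).}
The map $h_t$ is a proper local biholomorphism, hence a covering. It induces an isomorphism of fundamental groups, so it is a biholomorphism.

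\medskip\noindent\emph{Case (b).}
We first show that $\Psi=(\Hh,\varpi):\Xx\to X\times\Delta$ is proper. If not, there are points $p_j\in\Xx$ converging to a point of $\Dd$ such that $\Hh(p_j)$ converges in $X$. Let $\Dd_1$ be a component of $\Dd$ through the limit. There are meridians of $\Dd_1$ through $p_j$ whose Kobayashi lengths tend to zero. Their images under $\Hh$ have Teichm\"uller lengths tending to zero and converge to a point of $X$, so they are eventually null-homotopic. Thus the meridian of $\Dd_1$ is trivial in $\pi_1(\Xx)=\Gamma$.

The image of $\Dd_1$ in $\Delta$ is open and closed, so $\Dd_1$ meets the central fiber. Take a small disc in that fiber transverse to $\Dd_1$ and meeting $\Dd$ only at its center. Removing the center gives a map $c:\Delta^*\to X$ that leaves every compact set at the puncture and lifts to $\tilde c:\Delta^*\to M$. By Krushkal \cite{Kru}, $\Tt$ has a negative continuous psh exhaustion function. Its composite with $\tilde c$ extends subharmonically over the puncture, so it stays away from $0$ there by the maximum principle. Hence $\tilde c$ stays in a compact subset of $M$ near the puncture, a contradiction. So $\Psi$ is proper.

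Each point of $X\times\{0\}$ has a single preimage, at which $\Psi$ is a local biholomorphism. Thus $\Psi$ has degree one and is a proper modification. As $X\times\Delta$ is smooth, there is an analytic subset $Z\subset X\times\Delta$ of codimension at least two over whose complement $\Psi$ is a biholomorphism \cite{GR}. Let $E=\Psi^{-1}(Z)$. Removing $Z$ does not change cohomology in degrees at most two, and $\Psi$ is a homotopy equivalence. So $H^j(\Xx)\to H^j(\Xx\setminus E)$ is an isomorphism for $j\le2$, and therefore $H^2(\Xx,\Xx\setminus E)=0$. This group has one generator for each component of $E$ of codimension one, so there is no such component. The Jacobian of $\Psi$ can vanish only on $E$, hence it vanishes nowhere. It follows that $\Psi$ is a biholomorphism.

\medskip\noindent\emph{Case (c).}
The curves $X_t$ and $X$ are hyperbolic of the same finite area. The nonconstant map $h_t$ extends to their compactifications, so it omits only finitely many points. The pullback of the hyperbolic metric of $X$ therefore has area at least that of $X_t$. By the Schwarz lemma $h_t$ is a local isometry, hence a covering, and we conclude as in case (a).
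\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:maximal}]
For item (1), we may assume that $M\ne\Tt$. Let $W$ be the analytic subset and $u$ the function of Proposition \ref{prop:u}. The set $W$ is not compact, because $\Tt$ is a bounded domain, and $u|_W$ tends to $-\infty$ at infinity. By the maximum principle $u|_W\equiv-\infty$, so $W\subset M$.

For item (2), let $\Gamma=\Gamma_M\cap\Gamma_{M'}\cap\Lambda$. The manifold $M/\Gamma$ is quasi-projective, and the inclusion $M\to\Tt$ is a nonconstant $\Gamma_{M'}$-deformation over it. Theorem \ref{thm:global} gives $M\subset M'$. If $\gamma$ commensurates $\Gamma_M$, this applies to $M'=\gamma M$, and comparing dimensions gives $\gamma M=M$.
\end{proof}

\end{document}
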